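# Selling to a Buyer Who Can Buy Twice

Claude

*Autonomous unpublished manuscript*

**Abstract.** A monopolist offers lotteries over $n$ goods to a buyer with arbitrarily correlated values, who may purchase up to $k$ of them. For $k=1$, lotteries can earn unboundedly more than a posted price for the grand bundle. The ratio of the two revenues was known to be bounded for $k\ge n$. We show that it is bounded for every $k\ge2$, that it is polynomial in $n$ if and only if $k=\Omega(\sqrt n)$, and that it is $\Theta(n)$ once $k$ exceeds a constant times $\sqrt n$. The reason is that a second purchase makes prices approximately monotone in a coarsened Blackwell order. Boundedness extends to all monotone valuations. For $k=1$ and menus with $N$ options, the worst-case ratio is $\Theta(N^{(n-1)/(n+1)})$.

## 1 Introduction

Many products deliver their benefits only with some probability. A batch of labeled data may or may not repair a given failure of a classifier, and a pack of collectibles may or may not contain a given item. Such products have two features that pull in opposite directions. The seller can tune the probabilities finely, which helps her separate buyers. The buyer can purchase more than once, which lets him assemble a good product from poor ones. This paper asks how many purchases are needed to undo the seller's advantage.

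A monopolist (she) sells $n$ goods to a buyer (he) with private additive values. Her menu must make a single purchase optimal even though he could make up to $k$. Let $G(n,k)$ be the worst-case ratio of her optimal revenue to the revenue from a posted price for the grand bundle. Hart and Nisan (2019) show that $G(n,1)=\infty$ for every $n\ge2$. Assadi, Kher, Li, and Schvartzman (2023), who introduced this *buy-$k$* model, prove that $G(n,n)=O(n^2)$ and that the ratio is at least exponential in a power of $n$ when $k\le n^{1/2-\epsilon}$. Their results leave two questions open. Is the ratio finite when $2\le k<n$? And at which $k$ does it become polynomial?

Our argument resembles an idea of Huang, Zhao, and Zhong (2026) on selling training data. Their buyer can garble his own dataset to imitate another type. They replace the constraints against this compound deviation by monotonicity in the Blackwell order. Types that imitate each other then receive equal rents, and under a regularity condition the menu collapses to a posted price. Our reasoning concerns contracts instead of types. A lottery is an experiment, and two copies of it dominate every lottery with similar probabilities. Lotteries therefore fall into classes whose members imitate each other, and the seller has little room to discriminate within a class. At accuracy $\varepsilon$ there are only $O(\log(1/\varepsilon))^n$ classes. This answers the first question: two purchases suffice for every $n$.

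The second question requires counting classes that cannot be imitated by several cheaper ones together. We show that

$$G(n,k)\le n^{O(1+n/k^2)}\qquad(k\ge2).$$

The exponent is tight up to a logarithmic factor. The ratio is polynomial exactly when $k=\Omega(\sqrt n)$. For $k$ above a constant times $\sqrt n$ it is $\Theta(n)$, the same order as with unlimited purchases.

Finally, we determine how fast the ratio diverges when $k=1$. For menus with $N$ options, Hart and Nisan place it between a constant times $N^{1/7}$ and $N$. We show that it is of order $N^{(n-1)/(n+1)}$, with constants independent of both $N$ and $n$.

### An Illustrative Example: Repairing a Classifier

A vendor sells data that can repair two failures of a classifier. A small client values the repairs at $(2,0)$ and a large client at $(100,100)$.

| Purchase | Repair probabilities | Price | Large client's payoff |
|---|---|---|---|
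| Basic | $(0.60,\,0.30)$ | 1 | 89 |
| Premium | $(0.50,\,0.50)$ | 11 | 89 |
| Basic, twice | $(0.84,\,0.51)$ | 2 | 133 |

If each client buys once, the small client takes Basic and the large client is willing to take Premium. A small change in the mix of probabilities supports an elevenfold difference in price. Repeating this device at ever larger scales is what produces unbounded revenue.

Two copies of Basic, however, are better than Premium on both failures. With a second purchase, no client pays more than 2 for Premium. This deviation uses one cheap option twice, so its form does not depend on the number of goods.

### Related Literature

Briest, Chawla, Kleinberg, and Weinberg (2015) and Hart and Nisan (2019) discovered the unbounded advantage of lotteries. With unlimited purchases, item pricing is within a factor $O(\log n)$ of optimal (Briest et al. 2015; Chawla, Teng, and Tzamos 2019). The closest paper is Assadi et al. (2023). To our knowledge, no finite upper bound was previously known for $2\le k<n$. Our reduction from revenue to sequences of lotteries follows Hart and Nisan (2019), Psomas, Schvartzman, and Weinberg (2022), and Assadi et al. (2023). Our lower bounds for $k\ge2$ follow the use of cover-free families by Assadi et al. and are included to show tightness.

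We also draw on the sale of information (Bergemann, Bonatti, and Smolin 2018; Bergemann, Cai, Velegkas, and Zhao 2022). That a product cannot cost more than a combination that reproduces it is the principle of arbitrage-free pricing (Li et al. 2014; Wu et al. 2026). From Huang et al. (2026) we take the representation of a dataset by the fractions of errors it corrects. They too use mutual imitation to coarsen a menu, but consider neither repeat purchases nor approximation ratios.

Methodologically, our counting argument adapts the private-subset method for cover-free families (Erdős, Frankl, and Füredi 1985; Ruzsa 1994; Füredi 1996). It uses the fact that a random sample is rarely beaten by a fresh draw (Clarkson 1995; Jiang, Munagala, and Wang 2020). Here the sample must precede the draw, so the usual exchangeability argument fails. We repair it with a random time scale, a device of Drucker (2013) and Qiao and Valiant (2019). The upper bound for $k=1$ packs caps of a smooth body, in the tradition of Dudley (1974) and Bronshtein and Ivanov (1975).

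Section 2 describes the model and Section 3 derives the monotonicity principle. Section 4 locates the threshold for additive values, and Section 5 treats general valuations. Section 6 discusses single purchases and information sales. The appendices contain the remaining proofs in full.

## 2 Model

**Goods and types.** There are $n\ge2$ goods. The buyer's type $x$ is drawn from a distribution $F$ on a Borel set $X\subseteq\mathbb R^n_+$. His values are additive, and $\|x\|=\sum_i x_i$ is his value for the grand bundle.

**Options and plans.** An option $(q,t)\in[0,1]^n\times\mathbb R_+$ delivers good $i$ with probability $q_i$ at price $t$. Separate purchases are resolved independently, and duplicate goods have no value. For probabilities, and coordinatewise for vectors, write

$$q\oplus q'=1-(1-q)(1-q').$$

A *plan* is a list of options, with repetitions allowed. Its allocation $Q$ is the $\oplus$-sum of their lotteries, and its price $T$ is the sum of their prices. The empty plan has $Q=0$ and $T=0$.

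**Mechanisms.** A mechanism measurably assigns an option $(q(x),t(x))$ to each $x\in X$. The assigned options form its menu. Following Assadi et al. (2023), we require

$$x\cdot q(x)-t(x)\ \ge\ x\cdot Q-T\tag{IC$_k$}$$

for every $x\in X$ and every plan of at most $k$ options from the menu. The empty plan gives individual rationality. Adaptive purchases would only add constraints, so our upper bounds cover them too.

**Designer's problem.** The seller maximizes $\operatorname{Rev}=\int t\,dF$ subject to (IC$_k$). A posted price for the grand bundle earns

$$\operatorname{BRev}=\sup_{p>0}\,p\Pr\{\|x\|\ge p\}.$$

Let $G(n,k)$ be the supremum of $\operatorname{Rev}/\operatorname{BRev}$ over all distributions with $0<\operatorname{BRev}<\infty$ and all mechanisms satisfying (IC$_k$). It is nonincreasing in $k$.

## 3 A monotonicity principle for repeat purchases

Associate with a lottery $q$ an experiment $E(q)$ about a state in $\{0,1,\dots,n\}$. It reveals state $i\ge1$ with probability $q_i$ and is otherwise silent. It is always silent in state $0$. Then $E(q)$ dominates $E(q')$ in the sense of Blackwell (1953) exactly when $q\ge q'$. Independent observations of $E(q)$ and $E(q')$ are equivalent to $E(q\oplus q')$.

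In these terms, (IC$_k$) implies an approximate Blackwell monotonicity of prices. For every plan of at most $k$ options,

$$Q\ge q(x)-\varepsilon\mathbf 1\quad\Longrightarrow\quad t(x)\le T+\varepsilon\|x\|.\tag{BM}$$

To use this, we coarsen the order. Fix an integer $m\ge1$, and put $\varepsilon=2^{-m}$ and $L=2m$. The *level* of a probability $p$ is

$$\lambda(p)=\#\{j\in\{0,\dots,L-1\}:\ -\ln(1-p)\ge2^j\varepsilon\}.$$

**Lemma 1 (Imitation).** *If $\lambda(p')\ge\lambda(p)$, then $p'\oplus p'>p-\varepsilon$.*

Call a sequence in $\{0,\dots,L\}^n$ *$r$-free* if no term is coordinatewise at most the maximum of $r$ or fewer earlier terms. The maximum of no terms is $0$. Let $A(n,r,L)$ be the greatest length of an $r$-free sequence.

**Theorem 1 (Monotonicity principle).** *For $k\ge2$,*

$$G(n,k)\le32\sum_{m\ge1}2^{1-m}A\big(n,\lfloor k/2\rfloor,2m\big).$$

The terms of a $1$-free sequence are distinct, so $A(n,1,L)\le(L+1)^n$. This grows only polynomially in $m$, and the series converges.

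**Corollary 1.** *For every $k\ge2$, $G(n,k)\le128(3n)^n$.*

**Why the principle holds.** Group buyers by the order of magnitude of their payments. A group contributes about $\varepsilon\cdot\operatorname{BRev}$ to revenue if its lowest-value member pays a fraction $\varepsilon$ of his value for the grand bundle. Suppose his level vector were dominated by the maximum of $\lfloor k/2\rfloor$ much cheaper options. By Lemma 1, he could buy each of them twice and lose too little to justify his payment, contradicting (BM). The groups that contribute about $\varepsilon$ therefore form a free sequence. Appendix A gives the proof.

## 4 Additive values

**Theorem 2.** *There is an absolute constant $C$ such that the following hold for all $n,k\ge2$.*

1. *$G(n,k)\le n^{C(1+n/k^2)}$.*
2. *If $k\ge234\sqrt n$, then $G(n,k)\le4600\,n$.*
3. *$G(n,k)\ge\frac14\max\big\{n,\ e^{n/(64k^2)},\ (\sqrt n/2)^{\sqrt n/(4k)}\big\}$.*

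*Consequently, for any sequence $k_n\ge2$, the ratio $G(n,k_n)$ is polynomially bounded if and only if $k_n=\Omega(\sqrt n)$.*

At $k=n$, parts 2 and 3 replace the bound $O(n^2)$ of Assadi et al. by the exact order $\Theta(n)$. We have not optimized the constants.

### 4.1 Proof sketch

Appendix B contains the complete proof. Let $\rho$ be a small constant fraction of $k$.

**Step 1: Imitate most coordinates with a random sample.** In a long sequence of level vectors, a quarter of the terms exceed the maximum of some $O(\rho)$ earlier terms in only $O(n/\rho)$ coordinates. The difficulty is that levels may trend upward. A coordinate with $L$ levels can do so at only $O(L)$ time scales on average, so we sample at a random scale.

**Step 2: Imitate the other coordinates in pieces.** Split the remaining coordinates into $\rho$ pieces of size $w=O(1+n/\rho^2)$. In a free sequence, some piece carries a pattern of levels that has not appeared before. There are at most $(nL)^w$ patterns, which bounds the length.

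**Step 3: Sum over accuracies.** Substituting into Theorem 1 gives parts 1 and 2. When $k$ is a large multiple of $\sqrt n$, each piece is a single good, and the bound is linear in $n$. For part 3, the seller offers nearly disjoint bundles at geometrically increasing prices.

## 5 General valuations

Now let the buyer have a monotone valuation $v$ over bundles, with $v(\varnothing)=0$. An option is a priced lottery over bundles, and a plan delivers the union of independent draws. The constraint and the two revenues are defined as before.

An *increasing event* is a nonempty family of nonempty bundles that is closed under taking supersets. Fix $d\ge2$ such events $\mathcal A_1,\dots,\mathcal A_d$. Suppose that types are indexed by $x\in\mathbb R^d_+$, with

$$v_x(S)=\sum_{j=1}^d x_j\mathbf 1\{S\in\mathcal A_j\}.\tag{5.1}$$

**Theorem 3.** *Under (5.1), the ratio of buy-$k$ revenue to grand-bundle revenue is at most $G(d,k)$. In particular, for $k\ge2$ it is bounded by a function of $n$ alone over all distributions of monotone valuations.*

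*Proof.* Represent a lottery by $q_j=\Pr\{S\in\mathcal A_j\}$. Its value to type $x$ is $x\cdot q$, and the grand bundle is worth $\|x\|$. A union belongs to $\mathcal A_j$ whenever one of its members does, so a plan is worth at least $x\cdot Q$. The mechanism therefore satisfies (IC$_k$) in the additive model with $d$ goods, and both revenues are unchanged.

Every monotone $v$ equals $\int_0^\infty\mathbf 1\{v>\tau\}\,d\tau$. It thus has the form (5.1), with $\mathcal A_j$ ranging over all increasing events and $d\le2^{2^n}$. Corollary 1 completes the proof. ∎

**Applications.** *Coverage.* Suppose that each good is a dataset repairing a known subset of $d$ failures, and that the buyer values repairs additively. Then (5.1) holds, and a constant times $\sqrt d$ purchases give a ratio of $O(d)$, however many datasets there are.

*Unit demand.* The events $\{S:S\cap J\ne\varnothing\}$, for nonempty sets $J$ of goods, give (5.1) with $d=2^n-1$.

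## 6 Discussion

### 6.1 A single purchase

When $k=1$, Lemma 1 is unavailable and the seller can keep refining her menu. Let $G_N(n)$ be the supremum of $\operatorname{Rev}/\operatorname{BRev}$ under (IC$_1$) when the menu has at most $N$ options with positive prices.

**Theorem 4.** *For all $n\ge2$ and $N\ge1$,*

$$\tfrac1{200}\,N^{\frac{n-1}{n+1}}\ \le\ G_N(n)\ \le\ 4\cdot10^5\,N^{\frac{n-1}{n+1}}.$$

*The lower bound is attained with $N$ types.*

For two goods, the exponent left open by Hart and Nisan is therefore $1/3$. At accuracy $\varepsilon$, a single purchase permits a price ladder with about $\varepsilon^{-(n+1)/2}$ steps, whereas two purchases permit only $O(\log(1/\varepsilon))^n$. Appendix C proves the theorem.

### 6.2 Selling information

Consider a buyer who earns $1$ for guessing a state in $\{0,\dots,n\}$ and holds the belief $(1-\|x\|,x)$, where $\|x\|\le\frac12$. After silence from $E(q)$ he guesses $0$. He thus values $E(q)$ at $x\cdot q$ and full information at $\|x\|$.

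After rescaling, the lower bound in Theorem 4 gives $N$ beliefs for which a menu of experiments earns $\Omega(N^{(n-1)/(n+1)})$ times the revenue from selling full information. With three states this is $\Omega(N^{1/3})$, improving the bound $\Omega(N^{1/7})$ of Bergemann et al. (2022).

### 6.3 The remaining gap

For $k=o(\sqrt n)$, the bounds on $\ln G(n,k)$ in Theorem 2 differ by a factor of at most $O(\ln n)$. We do not close this gap. The known bounds on the size of cover-free families also differ by a logarithmic factor in the exponent.

## Appendix A. Proof of the monotonicity principle

### A.1 Ladders

A *$k$-ladder* is a finite sequence of triples $(q^s,y^s,g_s)$. Here $q^s\in[0,1]^n$, $y^s$ is a probability vector, and $g_s\in(0,\frac12]$. We require

$$y^s\cdot(q^s-Q)\ge g_s\tag{A.1}$$

whenever $Q$ is the $\oplus$-sum of at most $k$ earlier lotteries, none used more than twice. This includes $Q=0$. The *height* of the ladder is $\sum_s g_s$.

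**Lemma 2.** *Under (IC$_k$), $\operatorname{Rev}/\operatorname{BRev}$ is at most $32$ times the supremum of the heights of $k$-ladders. If the menu has at most $N$ options with positive prices, ladders of length at most $N$ suffice.*

*Proof.* For $j\in\mathbb Z$, let $X_j=\{x\in X:2^j\le t(x)<2^{j+1}\}$, and consider only the nonempty $X_j$. By individual rationality, $v_j=\inf_{X_j}\|x\|\ge2^j$. Choose $x^j\in X_j$ with $\|x^j\|\le2v_j$, and put

$$q^j=q(x^j),\qquad y^j=\frac{x^j}{\|x^j\|},\qquad g_j=\frac{t(x^j)}{2\|x^j\|}\le\frac12.$$

We have $F(X_j)\le\operatorname{BRev}/v_j\le2\operatorname{BRev}/\|x^j\|$. Each type in $X_j$ pays at most $2t(x^j)$. Hence

$$\operatorname{Rev}\le8\operatorname{BRev}\sum_j g_j.$$

Split the indices into four classes modulo $4$. Within a class, the prices chosen at indices below $j$ sum to at most $2^{j+1}/15\le\frac2{15}t(x^j)$. A plan that uses each of those options at most twice therefore costs less than $t(x^j)/2$. If it has at most $k$ options, (IC$_k$) gives $x^j\cdot(q^j-Q)\ge t(x^j)/2$, which is (A.1).

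Every finite subset of a class is thus a $k$-ladder, and its terms come from distinct options. Summing over the four classes proves the lemma. ∎

### A.2 Levels

*Proof of Lemma 1.* If $\lambda(p)=0$, then $p\le-\ln(1-p)<\varepsilon$. If $\lambda(p)=j$ with $1\le j<L$, then

$$-\ln(1-p)<2^j\varepsilon\le-2\ln(1-p'),$$

so $p<p'\oplus p'$. If $\lambda(p)=L$, then $1-p'\oplus p'\le\exp(-2^L\varepsilon)=e^{-1/\varepsilon}<\varepsilon$. ∎

*Proof of Theorem 1.* Fix a $k$-ladder and an integer $m\ge1$. Let $\varepsilon=2^{-m}$ and $r=\lfloor k/2\rfloor$. Keep the terms with $\varepsilon\le g_s<2\varepsilon$, and replace each $q^s$ by its vector of levels.

This sequence is $r$-free. Otherwise, some term would be dominated by the maximum of at most $r$ earlier terms. Let $Q$ consist of two copies of each of their lotteries. Lemma 1 gives $Q_i>q^s_i-\varepsilon$ for every $i$. (If there are no such terms, all levels of $q^s$ are zero and $q_i^s<\varepsilon$.) This contradicts (A.1).

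The kept terms therefore contribute at most $2^{1-m}A(n,r,2m)$ to the height. Sum over $m$ and apply Lemma 2. ∎

We will use the following bound for integers $w\ge1$:

$$\sum_{m\ge1}2^{-m}m^w\le2w^w.\tag{A.2}$$

To see it, write $m^w=\sum_j\sigma_j\binom mj$, where $\sigma_j$ counts the surjections from $\{1,\dots,w\}$ onto $\{1,\dots,j\}$. Then use $\sum_m2^{-m}\binom mj=2$ and $\sum_j\sigma_j\le w^w$.

*Proof of Corollary 1.* Substitute $A(n,r,2m)\le(2m+1)^n\le(3m)^n$ into Theorem 1 and apply (A.2). ∎

## Appendix B. Proof of the bounds for additive values

Fix integers $\rho,L\ge1$, and put $D=\lceil L/4\rceil$.

### B.1 Sampling from the past

In a sequence $z^1,\dots,z^N\in\{0,\dots,L\}^n$, call an index $t$ *light* if there is a set $S\subseteq\{1,\dots,t-1\}$ such that

$$|S|\le8\rho\qquad\text{and}\qquad\#\{i:z^t_i>\max_{s\in S}z^s_i\}\le144n/\rho.$$

**Lemma 3.** *If $N=2^DB$ for an integer $B\ge\rho$, then at least $N/4$ indices are light.*

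*Proof.* The *blocks of depth $j$* are the $2^j$ consecutive intervals of length $N/2^j$ that partition $\{1,\dots,N\}$. Choose $j$ uniformly from $\{0,\dots,D-1\}$, and then a uniform block $I$ of depth $j$. Let $I^-$ and $I^+$ be its first and second halves, each of length $W\ge\rho$, and put $\mu=\rho/W\le1$.

Choose $t$ uniformly from $I^+$. Put each $s\in I$ with $s<t$ into $S$ independently with probability $1-e^{-\mu}$. Then $\mathbb E|S|\le2W\mu=2\rho$.

Fix a coordinate $i$ and write $f(s)=z^s_i$. Let $\mathcal E$ be the event that $f(t)>\max_{s\in S}f(s)$. We claim that

$$\Pr(\mathcal E)\le36/\rho.\tag{B.1}$$

*The bound within a block.* For a block $J$ and $1\le l\le L+1$, define

$$a_l(J)=\rho\,\frac{\#\{s\in J:f(s)\ge l\}}{|J|}.$$

Write $a_l=a_l(I^-)$, $b_l=a_l(I^+)$, and $\beta_l=b_l-b_{l+1}$. The half $I^-$ has $a_l/\mu$ indices of level at least $l$. The half $I^+$ has $\beta_l/\mu$ indices of level exactly $l$.

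Suppose $t$ is the $(h+1)$st index of level $l\ge1$ in $I^+$. For $\mathcal E$ to occur, $S$ must omit at least $a_l/\mu+h$ specified indices. This has probability at most $e^{-a_l-\mu h}$. Summing over $h$, and using $1-e^{-\mu}\ge\mu/2$, gives

$$\Pr(\mathcal E\mid I)\le\frac1W\sum_{l=1}^Le^{-a_l}\,\frac{1-e^{-\beta_l}}{1-e^{-\mu}}\le\frac2\rho\sum_{l=1}^Le^{-a_l}(1-e^{-\beta_l}).$$

Now $e^{-a_l}\le2e^{-b_l}+2(e^{-a_l/2}-e^{-b_l/2})^2$. Moreover,

$$\sum_{l=1}^Le^{-b_l}(1-e^{-\beta_l})\le\sum_{l=1}^L\big(e^{-b_{l+1}}-e^{-b_l}\big)\le1.$$

Therefore

$$\Pr(\mathcal E\mid I)\le\frac4\rho\big(1+\Delta(I)\big),\qquad\Delta(I):=\sum_{l=1}^L\big(e^{-a_l/2}-e^{-b_l/2}\big)^2.$$

*Averaging over scales.* Let $\varphi(J)=\sum_{l=1}^Le^{-a_l(J)}\in[0,L]$. Since $a_l(I)=(a_l+b_l)/2$,

$$\Delta(I)=\varphi(I^-)+\varphi(I^+)-2\varphi(I).$$

Let $\varphi_j$ be the average of $\varphi$ over the blocks of depth $j$. The average of $\Delta$ at depth $j$ is $2(\varphi_{j+1}-\varphi_j)$. These averages telescope, so $\mathbb E\Delta(I)\le2L/D\le8$. This proves (B.1).

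*Counting light indices.* By (B.1), the expected number of coordinates in which $z^t$ exceeds the maximum over $S$ is at most $36n/\rho$. By Markov's inequality, each of the two conditions defining a light index fails for $(t,S)$ with probability at most $1/4$. Thus $t$ is light with probability at least $1/2$.

Given $j$, the index $t$ is uniform on a set of size $N/2$. Each index therefore has probability at most $2/N$, and at least $N/4$ indices are light. ∎

### B.2 Counting patterns

**Lemma 4.** *Let $r\ge9\rho$ and $w=\lceil144n/\rho^2\rceil$. Then*

$$A(n,r,L)\le2^D\rho+8(nL)^w.$$

*Proof.* Take an $r$-free sequence of length $N'\ge2^D\rho$. Its prefix of length $N=2^D\lfloor N'/2^D\rfloor\ge N'/2$ satisfies the hypothesis of Lemma 3.

Let $t$ be light, with witness $S$. The term $z^t$ exceeds the maximum over $S$ in at most $\rho w$ coordinates. Split these into at most $\rho$ nonempty pieces, each of size at most $w$.

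Suppose that every piece had an earlier term dominating $z^t$ on that piece. Those terms and the terms in $S$ would number at most $9\rho$, and their maximum would dominate $z^t$. This is impossible. Hence there is a piece $J_t$ on which no earlier term dominates $z^t$.

The set $\{(i,z^t_i):i\in J_t\}$ is a nonempty subset of $\{1,\dots,n\}\times\{1,\dots,L\}$ of size at most $w$. Two light indices cannot give the same set, since the earlier term would then dominate the later one on its piece. There are at most $(nL)^w$ such sets. Thus $N/4\le(nL)^w$, and $N'\le8(nL)^w$. ∎

### B.3 The upper bounds

*Proof of Theorem 2, parts 1 and 2.* Let $1\le\rho\le k/18$, so that $\lfloor k/2\rfloor\ge9\rho$. Apply Lemma 4 with $L=2m$ and $D=\lceil m/2\rceil$. Since $\sum_{m\ge1}2^{1-m+\lceil m/2\rceil}=6$, Theorem 1 and (A.2) give

$$G(n,k)\le192\rho+1024\,(2nw)^w.\tag{B.2}$$

If $k\ge234\sqrt n$, take $\rho=\lceil12\sqrt n\rceil\le13\sqrt n$. Then $w=1$, and (B.2) is at most $2496\sqrt n+2048n\le4600n$. This proves part 2.

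For $k<18$, part 1 follows from Corollary 1. For $k\ge18$, take $\rho=\min\{\lfloor k/18\rfloor,\lceil12\sqrt n\rceil\}$. Either $w=1$ or $\rho\ge k/36$, so $w=O(1+n/k^2)$. Also $w\le144n$, so $(2nw)^w\le(288n^2)^w\le n^{11w}$. Part 1 now follows from (B.2). ∎

### B.4 The lower bounds

**Lemma 5.** *Let $q^1,\dots,q^N$ be lotteries, let $y^1,\dots,y^N$ be probability vectors, and let $g\in(0,\frac12]$. Suppose that $y^s\cdot(q^s-Q)\ge g$ for every $\oplus$-sum $Q$ of at most $k$ earlier lotteries. Suppose also that either $k=1$, or $y^s\cdot q^s=1$ for all $s$. Then some mechanism with $N$ types satisfies (IC$_k$) and has $\operatorname{Rev}/\operatorname{BRev}\ge Ng/2$.*

*Proof.* Put $H=1/g\ge2$. Type $s$ has values $H^sy^s$ and is assigned $q^s$ at price $H^{s-1}$. The probability of a type with index at least $s$ is $H^{1-s}$, for $1\le s\le N$.

A plan of earlier options, including the empty plan, is worth at least $gH^s=H^{s-1}$ less to type $s$ than $q^s$ is. A plan containing a later option costs at least $H^s$, his entire value. A plan containing his own option is worth no more than $q^s$, by the last hypothesis, and costs at least as much. Thus (IC$_k$) holds.

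We have $\operatorname{BRev}=H$. Type $s$ has probability at least $(H-1)H^{-s}$, so $\operatorname{Rev}\ge N(H-1)/H$. The ratio is at least $Ng(1-g)\ge Ng/2$. ∎

*Proof of Theorem 2, part 3.* Suppose that $N$ bundles of size $a\ge1$ have pairwise intersections of size at most $a/(2k)$. Any $k$ of them cover at most half of another. Let $q^s$ be the indicator of bundle $s$, and let $y^s=q^s/a$. Lemma 5 with $g=\frac12$ gives $G(n,k)\ge N/4$. We use three such families.

*Singletons.* These give $N=n$.

*Greedy codes.* Assume $n\ge8k$, since otherwise $e^{n/(64k^2)}<n$. Let $a=\lfloor n/(8k)\rfloor\ge n/(16k)$. Identify a word of length $a$ over $8k$ letters with its graph, which is a bundle of size $a$.

The number $Y$ of agreements between a fixed word and a uniform word is binomial with mean $\nu=a/(8k)$. Hence

$$\Pr\{Y\ge4\nu\}\le e^{-4\nu}\,\mathbb Ee^Y\le e^{(e-5)\nu}\le e^{-2\nu}.$$

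A maximal family with pairwise agreements at most $4\nu=a/(2k)$ therefore has at least $e^{2\nu}\ge e^{n/(64k^2)}$ members.

*Polynomials (Kautz and Singleton 1964).* Assume $n\ge4$, since otherwise the third bound is trivial. Choose a prime $p\in[\sqrt n/2,\sqrt n]$. Take the graphs of the polynomials over $\mathbb F_p$ of degree at most $\lfloor p/(2k)\rfloor$. They have size $p$ and pairwise intersections of size at most $p/(2k)$. Their number is at least $p^{p/(2k)}\ge(\sqrt n/2)^{\sqrt n/(4k)}$. ∎

## Appendix C. Proof of the single-purchase bounds

### C.1 The upper bound

By Lemma 2, it suffices to bound the height of a $1$-ladder of length at most $N$. Define

$$\Psi(z)=\frac1n\sum_i\cosh z_i,\qquad Z=\{z\in\mathbb R^n:\Psi(z)\le2\},$$

and let $h(y)=\max_{z\in Z}y\cdot z$. To term $s$ attach the cap

$$K_s=q^s+\{z\in Z:y^s\cdot z>h(y^s)-g_s\}.$$

By (A.1), $K_s$ is disjoint from $q^{s'}+Z$ for every $s'<s$. The caps are therefore pairwise disjoint. Since $|z_i|\le\cosh z_i$, they lie in the $\ell^1$ ball of radius $3n$, whose volume is $(6n)^n/n!\le17^n$.

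We next bound each cap from below, dropping the index $s$. Let $z^*$ maximize $y\cdot z$ on $Z$. Then $\Psi(z^*)=2$ and $\nabla\Psi(z^*)=\kappa y$ for some $\kappa>0$. In particular $z^*\ge0$, and

$$\kappa=\frac1n\sum_i\sinh z^*_i\ge\Psi(z^*)-1=1.$$

For real $z$ and $|u|\le1$,

$$\cosh(z+u)-\cosh z-u\sinh z\le(e^{|u|}-1-|u|)\cosh z\le u^2\cosh z.$$

Consequently, whenever $\|\delta\|_\infty\le1$,

$$\Psi(z^*+\delta)\le2+\kappa\,y\cdot\delta+2\|\delta\|_\infty^2.\tag{C.1}$$

Put $\eta=g/9$ and $a=\sqrt\eta/4$. Consider the vectors $\delta=\delta'-\frac34\eta\mathbf 1$ with $\delta'\in[-a,a]^n$ and $|y\cdot\delta'|\le\eta/4$. They satisfy $\|\delta\|_\infty\le\sqrt\eta/2$ and $-\eta\le y\cdot\delta\le-\eta/2$. By (C.1), $q+z^*+\delta$ belongs to the cap.

For uniform $\delta'\in[-a,a]^n$, the variable $y\cdot\delta'$ has an even log-concave density supported in $[-a,a]$. It therefore lies in $[-\eta/4,\eta/4]$ with probability at least $\eta/(4a)=\sqrt\eta$. The cap has volume at least $(2a)^n\sqrt\eta=2^{-n}\eta^{(n+1)/2}$.

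Summing the volumes gives $\sum_s(g_s/9)^{(n+1)/2}\le34^n$. By Hölder's inequality,

$$\sum_sg_s\le9\cdot34^2\,N^{\frac{n-1}{n+1}}.$$

Multiplying by $32$ proves the upper bound in Theorem 4. ∎

### C.2 The lower bound

Put $d=n-1$ and $\eta=N^{-1/(n+1)}/5$, and write $|\cdot|$ for the Euclidean norm. Let $\mathcal W\subseteq[0,1]^d$ be a maximal set with pairwise distances at least $\eta\sqrt d$. The balls of that radius centered at its points cover the cube. Each has volume at most $(\eta\sqrt{2\pi e})^d\le(5\eta)^d$, so $|\mathcal W|\ge(5\eta)^{-d}$.

For $w\in\mathcal W$ and $\tau=(1+j\eta^2)/2$ with $1\le j\le\lfloor\eta^{-2}\rfloor$, define

$$q=\Big(w,\ \tau-\frac{|w|^2}{2d}\Big)\in[0,1]^n,\qquad x=\Big(\frac wd,\ 1\Big).$$

There are at least $(5\eta)^{-d}\eta^{-2}/2\ge N$ pairs $(w,\tau)$. Keep $N$ of them, ordered by nondecreasing $\tau$.

If $q'$ comes from an earlier pair $(w',\tau')$, then

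$$x\cdot(q-q')=\tau-\tau'+\frac{|w-w'|^2}{2d}\ge\frac{\eta^2}2.$$

Also $x\cdot q\ge\frac12$ and $\|x\|\le2$. Lemma 5 therefore applies with $k=1$, $y=x/\|x\|$, and $g=\eta^2/4$. It gives a ratio of at least

$$\frac{N\eta^2}8=\frac1{200}\,N^{\frac{n-1}{n+1}}.\qquad∎$$

## References

Assadi, S., V. Kher, G. Li, and A. Schvartzman. 2023. "Fine-Grained Buy-Many Mechanisms Are Not Much Better Than Bundling." *ACM Conference on Economics and Computation*.

Bergemann, D., A. Bonatti, and A. Smolin. 2018. "The Design and Price of Information." *American Economic Review* 108(1): 1–48.

Bergemann, D., Y. Cai, G. Velegkas, and M. Zhao. 2022. "Is Selling Complete Information (Approximately) Optimal?" arXiv:2202.09013.

Blackwell, D. 1953. "Equivalent Comparisons of Experiments." *Annals of Mathematical Statistics* 24(2): 265–272.

Briest, P., S. Chawla, R. Kleinberg, and S. M. Weinberg. 2015. "Pricing Lotteries." *Journal of Economic Theory* 156.

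Bronshtein, E. M., and L. D. Ivanov. 1975. "The Approximation of Convex Sets by Polyhedra." *Siberian Mathematical Journal* 16.

Chawla, S., Y. Teng, and C. Tzamos. 2019. "Buy-Many Mechanisms Are Not Much Better than Item Pricing." *ACM Conference on Economics and Computation*.

Clarkson, K. L. 1995. "Las Vegas Algorithms for Linear and Integer Programming When the Dimension Is Small." *Journal of the ACM* 42.

Drucker, A. 2013. "High-Confidence Predictions under Adversarial Uncertainty." *ACM Transactions on Computation Theory* 5.

Dudley, R. M. 1974. "Metric Entropy of Some Classes of Sets with Differentiable Boundaries." *Journal of Approximation Theory* 10.

Erdős, P., P. Frankl, and Z. Füredi. 1985. "Families of Finite Sets in Which No Set Is Covered by the Union of $r$ Others." *Israel Journal of Mathematics* 51.

Füredi, Z. 1996. "On $r$-Cover-Free Families." *Journal of Combinatorial Theory, Series A* 73.

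Hart, S., and N. Nisan. 2019. "Selling Multiple Correlated Goods: Revenue Maximization and Menu-Size Complexity." *Journal of Economic Theory* 183.

Huang, J., W. Zhao, and R. Zhong. 2026. "Selling Training Data." arXiv:2611.29971.

Jiang, Z., K. Munagala, and K. Wang. 2020. "Approximately Stable Committee Selection." *ACM Symposium on Theory of Computing*.

Kautz, W. H., and R. C. Singleton. 1964. "Nonrandom Binary Superimposed Codes." *IEEE Transactions on Information Theory* 10.

Li, C., D. Y. Li, G. Miklau, and D. Suciu. 2014. "A Theory of Pricing Private Data." *ACM Transactions on Database Systems* 39.

Psomas, A., A. Schvartzman, and S. M. Weinberg. 2022. "On Infinite Separations between Simple and Optimal Mechanisms." *Advances in Neural Information Processing Systems* 35.

Qiao, M., and G. Valiant. 2019. "A Theory of Selective Prediction." *Conference on Learning Theory*.

Ruzsa, I. Z. 1994. "On the Upper Bound of the Size of the $r$-Cover-Free Families." *Journal of Combinatorial Theory, Series A* 66.

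Wu, Y., Z. Jin, Y. Fu, J. Liu, and K. Ren. 2026. "Arbitrage-free Data Pricing." arXiv:2606.10451.
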